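# PL foliations, pseudoisotopies and Epstein's simplicity question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the abelianization of the group of compactly supported PL homeomorphisms of $\mathbb R^n$ is the group of components of the *smooth* pseudoisotopy space of $D^{n-1}$. This answers Epstein's 1970 question on the simplicity of PL homeomorphism groups: yes in all dimensions other than 4 and 5, and no in those two. We also show that the PL Haefliger–Thurston conjecture holds in codimension $n$ if and only if $n\le3$.

## 1. Introduction

For a connected PL $n$-manifold $M$, let $\mathrm{PL}_0(M)$ be the discrete group of PL homeomorphisms that are PL isotopic to the identity with compact support in the interior. By the Alexander trick, $\mathrm{PL}_0(\mathbb R^n)$ is the group $\mathrm{PL}_c(\mathbb R^n)$ of all compactly supported PL homeomorphisms.

Let $\Gamma_n$ be the étale groupoid of germs of PL homeomorphisms of $\mathbb R^n$. Let $\nu\colon B\Gamma_n\to B\mathrm{PL}_n$ classify the normal microbundle, and let $X_n=\overline{B\Gamma}{}^{\rm PL}_n$ be its homotopy fibre. We consider two problems.

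* **Epstein's question** [E]. Is $\mathrm{PL}_0(M)$ simple?
* **The PL Haefliger–Thurston conjecture** (see [N1]). $X_n$ is $2n$-connected.

**Previous results.** Epstein proved that the commutator subgroup of $\mathrm{PL}_0(M)$ is simple, and answered his question positively for $n=1$. Haefliger's argument shows that $X_n$ is $n$-connected. Greenberg [G1, G2] constructed models of $B\Gamma_1$ and $B\Gamma_2$, and the first shows that $X_1$ is 2-connected. Nariman [N1] proved that $X_2$ is 4-connected and deduced simplicity for oriented compact surfaces.

For $n\ge3$ both problems were open, and it was not known whether $X_n$ is $(n+1)$-connected. See [N1, §1] and [NY, §9].

**New results.** Let $\mathcal P(D^d)$ be the group of diffeomorphisms of $D^d\times I$ fixing $D^d\times0\cup\partial D^d\times I$. Let $B\mathrm{PL}(S^{n-1})$ classify PL sphere bundles.

**Theorem A.** *For $n\ge2$, the map $\nu$ lifts to a map $B\Gamma_n\to B\mathrm{PL}(S^{n-1})$ whose homotopy fibre is $(n+1)$-connected, and $(n+3)$-connected if $n\ne5,6$. The lift induces homomorphisms*
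$$\pi_{n+1+k}(X_n)\longrightarrow\pi_k\mathcal P(D^{n-1})$$
*which are bijective for $k=0$ and surjective for $k=1$. If $n\neq5,6$, they are bijective for $k\le2$ and surjective for $k=3$.*

**Theorem B.** *For $n\ge2$,*
$$H_1(\mathrm{PL}_c(\mathbb R^n);\mathbb Z)\cong\pi_0\mathcal P(D^{n-1}).$$
*If $n\ne4,5$, then $\mathrm{PL}_0(M)$ is simple for every connected PL $n$-manifold $M$. The abelianization of $\mathrm{PL}_c(\mathbb R^4)$ is $\pi_0\mathrm{Diff}_\partial(D^4)$, and that of $\mathrm{PL}_c(\mathbb R^5)$ surjects onto this group. Neither $\mathrm{PL}_c(\mathbb R^4)$ nor $\mathrm{PL}_c(\mathbb R^5)$ is simple.*

Only the last sentence uses the recent theorem $\pi_0\mathrm{Diff}_\partial(D^4)\neq0$. This was announced by Gabai, Gay and Hartman and is proved in the preprint of Kang, Park and Taniguchi [KPT].

**Theorem C.** *$X_n$ is $2n$-connected if and only if $n\le3$. More precisely:*

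1. *$X_2$ is 5-connected and $X_3$ is 6-connected.*
2. *$\pi_{n+2}X_n\ne0$ for every $n\ge4$.*
3. *For $n\ge6$, $X_n$ is $(n+1)$-connected and $\pi_{n+2}X_n\cong H_2(\mathrm{PL}_c(\mathbb R^n);\mathbb Z)$. This group is $\mathbb Z/2$ for $n\ge12$.*

We make no claim about the smooth Haefliger–Thurston conjecture.

**Method.** In §3 we express $B\Gamma_n$ as a pushout involving only *homogeneous* PL maps. This generalizes Greenberg's models. In §4 we organize homogeneous PL geometry into a sheaf on $(n-1)$-manifolds and apply Kupers's delooping $h$-principle [K] to it on the closed manifold $S^{n-1}$. One corner of the pushout becomes a space of sections, and its low-degree homology cancels against another corner (§5). What remains is the difference between disc bundles and microbundles, which is measured by smooth pseudoisotopies (§6).

## 2. Tools

### 2.1. The $h$-principle

A PL-invariant sheaf $\Psi$ on $m$-manifolds assigns to each $U$ and each parameter space $P$ a set of structures on $P\times U$. These glue over open covers, and pull back along maps of $P$ and fibrewise open embeddings. We write $\Psi(U)$ for the simplicial set obtained by taking $P=\Delta^\bullet$.

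The sheaf is *microflexible* if the following holds for all compact $Q\subset R\subset U$. Given a family near $R$ parametrized by a simplex, every deformation of its germ near $Q$ extends for a short time to a deformation near $R$.

Let $E_M\to M$ be the fibration whose simplices are PL maps $s\colon\Delta^q\to M$ together with a germ of structure along the graph of $s$. Its fibre is equivalent to $Y=\Psi(\mathbb R^m)$, and it is trivial for open $M\subset\mathbb R^m$. Taking germs defines a map $\Psi(M)\to\mathrm{Sect}(E_M)$.

**Theorem 2.1.** *Suppose $\Psi$ is microflexible and every $U$ carries exactly one structure when $P$ is a point. Then the germ map is a weak equivalence for open $M$, and a homology equivalence, relative to the boundary, for compact $M$.*

The first assertion is Gromov's theorem ([Gr]; [KS, Essay V, Appendix A]). The second is [K, Theorem A(i)]; uniqueness of the structure implies its group-like condition (H).

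For $j<m$ the space $\Psi(S^j\times\mathbb R^{m-j})$ is connected, and so is $\Psi(D^m\text{ rel }\partial)$. Theorem 2.1 therefore gives
$$Y\text{ is $m$-connected},\qquad \pi_{m+1}Y\cong H_1(\Psi(D^m\text{ rel }\partial)).\tag{1}$$

For the sheaf of foliations one obtains the PL Mather–Thurston theorem ([K]; [N2]):
$$H_*(\mathrm{PL}_c(\mathbb R^n))\cong H_*(\Omega^nX_n).\tag{2}$$

Our parameter spaces are polyhedra. In [K], a family over a simplex is defined on a neighbourhood of the simplex. This gives equivalent spaces, and our microflexibility proof applies equally with a slightly larger simplex and two-sided time.

### 2.2. PL topology

We use the disc theorem and the following standard facts ([Hu]; [KL]; [KS, Essay II]).

* *Alexander trick.* The simplicial group of PL homeomorphisms of a disc relative to its boundary is contractible. Hence $\mathrm{PL}(D^{m+1})\simeq\mathrm{PL}(S^m)$ and $\mathrm{PL}(S^m,*)\simeq\mathrm{PL}_m$.
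* *Isotopy extension.* For compact $Q\subset R$, restriction from germs of open embeddings along $R$ to germs along $Q$ is a Kan fibration.
* *Union lemma.* A compact subset of a fibre of a PL submersion has a product neighbourhood. Proper PL submersions are bundles.
* *Uniqueness of collars.* The simplicial group of germs of automorphisms of $N\times[0,\infty)$ fixing $N\times0$ is contractible. Germs may be taken at a boundary point, or along the boundary if $N$ is compact.

For a stack $\mathcal S$ of groupoids on polyhedra, $|\mathcal S|$ is the realization of $[q]\mapsto N\mathcal S(\Delta^q)$. Forgetting a structure that always extends from $\partial\Delta^q$ to $\Delta^q$ induces a weak equivalence. A stack of bundles with additional structure realizes to the homotopy orbits of the structure group on the space of such structures. For an étale groupoid $\Gamma$, the stack $[\Gamma]$ of PL Haefliger $\Gamma$-structures realizes to $B\Gamma$.

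### 2.3. Discrete models

Call a set-valued functor *flat* if it is a filtered colimit of representable functors. Its category of elements is then weakly contractible.

Suppose a small category $J$ acts, through local bisections of an étale groupoid $\Gamma$, on open sets $U_j$ of the object space. Then
$$\operatorname{hocolim}_J U_j\longrightarrow B\Gamma\tag{3}$$
is a weak equivalence provided that, for every object $x$, the functor $j\mapsto\{\text{arrows from }x\text{ into }U_j\}$ is flat.

This is Segal's argument [S]. In the bisimplicial space used to prove Quillen's Theorem A, the projection to each $N_q\Gamma$ is a simplicial étale space with weakly contractible fibres. It is therefore an equivalence after realization.

## 3. A pushout for $B\Gamma_n$

Fix $n\ge2$ and put $m=n-1$. Let $\|\cdot\|$ be the maximum norm, $S^m$ its unit sphere, and $\mathbb R^n_*=\mathbb R^n\setminus0$.

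A PL map between cones is *homogeneous* if it commutes with positive dilations. Let $G$ be the discrete group of homogeneous PL homeomorphisms of $\mathbb R^n$. Let $\Lambda\subset\Gamma_n$ be the open subgroupoid of germs at points of $\mathbb R^n_*$ whose affine pieces are all linear. Define
$$\mathcal Q=\operatorname{hocolim}\big(B(G\ltimes\mathbb R^n)\leftarrow B(G\ltimes\mathbb R^n_*)\to B\Lambda\big).$$
Passing to germs gives a map $\mathcal Q\to B\Gamma_n$.

**Proposition 3.1.** *This map induces an isomorphism on the integral homology of the orientation double covers.*

*Proof.* Consider the following discrete categories.

* $\mathcal D$ consists of the compact PL $n$-balls in $\mathbb R^n$ and PL embeddings.
* $\mathcal H$ consists of the infinite cones on PL $m$-balls in $S^m$ and homogeneous PL embeddings.
* $\mathcal C$ is defined like $\mathcal H$, with the additional object $\mathbb R^n$.
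* $\mathcal M$ has the objects of $\mathcal H$. A morphism $C\to C'$ is an element $g\in G$ with $gC\subset C'$.

Each acts on the interiors of its objects, which are contractible. Small balls, or small cones, around a point show that the flatness condition for (3) holds. Thus $\mathcal D$, $\mathcal H$ and $\mathcal M$ model $\Gamma_n$, $\Lambda$ and $G\ltimes\mathbb R^n_*$ respectively.

In $\mathcal C$, the endomorphisms of $\mathbb R^n$ form the group $G$, and there is no morphism from $\mathbb R^n$ to an object of $\mathcal H$. The category of arrows from objects of $\mathcal H$ to $\mathbb R^n$ is equivalent to $\mathcal M$, since every such arrow is isomorphic to an inclusion. So $\operatorname{hocolim}_{\mathcal C}\operatorname{int}C$ is the double mapping cylinder of the homotopy colimits over $G$, $\mathcal M$ and $\mathcal H$. It is therefore equivalent to $\mathcal Q$ over $B\Gamma_n$.

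Let $\mathcal D_*$ be the category of pointed balls $(D,x)$, where $x$ *is allowed to lie on the boundary*. The tangent cone defines a functor $T\colon\mathcal D_*\to\mathcal C$. Let $\mathcal C'$ have as objects the balls $C_r=C\cap[-r,r]^n$, for $C\in\mathcal C$ and $r>0$, and as morphisms the homogeneous embeddings between them. Using $0$ as base point gives functors
$$\mathcal C'\to\mathcal D_*\xrightarrow{T}\mathcal C.$$
On both $\mathcal C'$ and $\mathcal D_*$, the functor $\mathrm{Hom}(C,T(-))$ is the colimit as $r\to0$ of the functors represented by $C_r$. By Quillen's Theorem A, both displayed functors induce weak equivalences. The inclusions $C_r\subset C$ now identify $\mathcal Q\to B\Gamma_n$ with the forgetful map $B\mathcal D_*\to B\mathcal D$.

A superscript $+$ will mean that morphisms preserve orientation. Let $\mathrm{Ch}_k(D)$ be the group of PL $k$-chains in the closed ball $D$. Then $\mathrm{Ch}_\bullet\to\mathbb Z$ is a resolution of functors on $\mathcal D^+$, and
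$$H_*(\mathcal D^+;\mathrm{Ch}_0)=H_*(B\mathcal D_*^+).$$
The proposition thus follows from Lemma 3.3 below. ∎

The next lemma is a dilation argument of a kind familiar from scissors congruence [D]. For a real vector space $V$, let $A_V=V\rtimes\langle\delta\rangle$ be the discrete group generated by the translations and by $\delta(v)=2v$.

**Lemma 3.2.** *If $\dim V=k\ge1$, then $H_*(A_V;\mathrm{Ch}_k(V))=0$. Equivalently, $\delta-1$ is invertible on $H_*(V;\mathrm{Ch}_k(V))$.*

*Proof.* Use the exact sequence
$$0\to\mathrm{Ch}_k(V)\to\dots\to\mathrm{Ch}_0(V)\to\mathbb Z\to0.$$
Sorting chains by their affine span gives
$$\mathrm{Ch}_j(V)=\bigoplus_{V'}\mathrm{Ind}_{A_{V'}}^{A_V}\mathrm{Ch}_j(V'),$$
where $V'$ runs over the $j$-dimensional linear subspaces. By induction and Shapiro's lemma, the terms with $0<j<k$ have no homology.

The augmentation induces $H_*(\langle\delta\rangle)\to H_*(A_V)$. This is an isomorphism, since for $q>0$ the element $\delta$ acts by $2^q$ on the rational vector space $H_q(V)=\bigwedge^q_{\mathbb Z}V$. So the top term has no homology either. The reformulation follows from the Wang sequence. ∎

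**Lemma 3.3.** *$H_*(\mathcal D^+;\mathrm{Ch}_k)=0$ for $k\ge1$.*

*Proof.* **Step 1: an affine model.** Let $\mathcal G$ be the following category. Its objects are pairs $(C,V)$, where $C\in\mathcal C$ and $V$ is a $k$-dimensional linear subspace with $C+V=C$. A morphism $(C,V)\to(C',V')$ is an orientation-preserving map $w\mapsto g(w)+b$. Here $b\in V'$, and $g$ is a homogeneous PL embedding with
$$g(V)=V',\qquad g(w+v)=g(w)+g(v)\quad(v\in V).$$
Let $\mathcal G_0$ be the subcategory where $b=0$. Then $\mathcal G$ is the Grothendieck construction of the functor on $\mathcal G_0$ sending $(C,V)$ to the group $V$. So there is a spectral sequence
$$H_p\big(\mathcal G_0;H_q(V;\mathrm{Ch}_k(V))\big)\Rightarrow H_{p+q}(\mathcal G;\mathrm{Ch}_k(V)).$$
The dilation $\delta$ is a natural automorphism of the identity functor of $\mathcal G_0$. It therefore acts as the identity on the homology of $\mathcal G_0$ with any coefficients. But $\delta-1$ is invertible on these coefficients by Lemma 3.2. Hence $H_*(\mathcal G;\mathrm{Ch}_k(V))=0$.

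It remains to identify this group with $H_*(\mathcal D^+;\mathrm{Ch}_k)$.

**Step 2: generic points.** Let $X\subset\mathbb R^n$ be a closed polyhedron. Its compact subpolyhedra of dimension $\le k$, modulo those of dimension $<k$, form a Boolean ring. Let $\Xi(X)$ be its Stone space, which is locally compact, Hausdorff and totally disconnected. We regard a point $\xi$ as an ultrafilter.

The $k$-simplices $\sigma\in\xi$ all span the same affine plane. Its orientations define a rank-one local system $o$ on $\Xi(X)$, and
$$\mathrm{Ch}_k(X)=\Gamma_c(\Xi(X);o).$$
A PL embedding induces an open embedding of Stone spaces, compatibly with $o$.

Now let $X$ be an object of $\mathcal D$ or $\mathcal C$. A *neighbourhood of $\xi$* is a compact polyhedron which is a neighbourhood in $X$ of the relative interior of some $k$-simplex $\sigma\in\xi$. Closed stars of such simplices in triangulations of $X$ are balls, and they are cofinal among neighbourhoods. We can therefore form and compose germs at $\xi$ of PL embeddings.

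Suppose an embedding $f$ is affine on each simplex of the star of $\sigma$. Let $x\in\operatorname{relint}\sigma$, and let $V$ be the direction space of $\sigma$. Near $\operatorname{relint}\sigma$ we have $X=x+T_xX$, and $T_xX$ is $V$-invariant. On the star,
$$f(x+w)=f(x)+g(w),$$
where $g$ is homogeneous and $g(w+v)=g(w)+g(v)$ for $v\in V$. This has three consequences.

(a) Every $(D,\eta)$ with $\eta\in\Xi(D)$ is isomorphic as a germ, by a translation, to some $(C,\xi)$ with $(C,V)\in\mathcal G$ and $\xi\in\Xi(V)$.

(b) Every orientation-preserving germ between two such pairs $(C,\xi)$ is the germ of a unique morphism of $\mathcal G$.

(c) Two embeddings that are simplexwise affine on the star of $\sigma$ have the same germ either at every point of $\Xi(\sigma)$ or at none.

**Step 3: comparison.** Let $T_{q,p}$ be the set of the following data:

* a string $(C_0,V_0)\to\dots\to(C_q,V_q)$ in $\mathcal G$;
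* a point $\xi\in\Xi(V_q)$ and an orientation-preserving germ $f\colon(C_q,\xi)\to D_0$;
* a string $D_0\to\dots\to D_p$ in $\mathcal D^+$.

Give the strings the discrete topology and the germs the sheaf topology. By (c), $T_{q,p}$ is Hausdorff. We obtain a bisimplicial space with two augmentations, given by $\xi$ and by $f(\xi)$:
$$\coprod\Xi(V_q)\longleftarrow T_{q,p}\longrightarrow\coprod\Xi(D_0).$$
The coproducts run over strings in $\mathcal G$ and $\mathcal D^+$ respectively. The augmentations and face maps are local homeomorphisms. Summation over fibres makes $\Gamma_c(T_{q,p};o)$ a double complex.

A fibre of the left augmentation is the nerve of the category of elements of $D\mapsto\{\text{germs }(C_q,\xi)\to D\}$. This functor is flat, because ball neighbourhoods are cofinal. A fibre of the right augmentation is the nerve of a category which has a terminal object by (a) and (b). So all fibres are weakly contractible.

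On a locally compact totally disconnected Hausdorff space, $\Gamma_c$ is exact. Applying it to the sheaves of chains of the fibres shows that both augmentations induce quasi-isomorphisms. Their targets are the bar complexes computing $H_*(\mathcal G;\mathrm{Ch}_k(V))$ and $H_*(\mathcal D^+;\mathrm{Ch}_k)$. Step 1 finishes the proof. ∎

## 4. Radial structures

### 4.1. Transverse hypersurfaces

Linear coordinates $(x,y)\in\mathbb R\times\mathbb R^m$ are *adapted* to $v\ne0$ if $v=(1,0)$. A subset $H\subset P\times\mathbb R^n_*$ is *transverse* at $(p_0,v)\in H$ if near that point it is the graph $x=h(p,y)$ of a PL function in adapted coordinates.

**(T1)** Transversality is an open condition, and radial projection $H\to P\times S^m$ is a local homeomorphism where it holds.

Indeed, $h$ is locally Lipschitz in $y$, uniformly in $p$. So $y\mapsto y-h(p,y)z$, for small $z$, and $y\mapsto y/h(p,y)$ are small Lipschitz perturbations of the identity near $(p_0,0)$. The first shows that $H$ is also a PL graph in the direction $(1,z)$. The second is radial projection. The same bound shows that $x-h(p,y)$ strictly increases along nearby rays.

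**(T2)** Transversality is preserved by $\Lambda$. In coordinates adapted to its source and target, an element of $\Lambda$ has the form $(x,y)\mapsto(x+\phi(y),g(y))$, with $\phi$ PL and $g$ a PL homeomorphism.

**(T3)** The radial maximum and minimum of two transverse hypersurfaces are transverse. Near a common point they are the graphs of $\max(h_1,h_2)$ and $\min(h_1,h_2)$.

**(T4)** A transverse hypersurface can be pushed outwards or inwards, strictly at a given point, with support in a given neighbourhood of that point. Replace $h$ by $h\pm\epsilon\psi$, where $\psi\ge0$ is a PL bump function of small support and $\epsilon$ is small. The estimate in (T1) shows that the result is transverse.

### 4.2. The sheaf

Let $\pi\colon L\to P$ be a PL submersion with $m$-dimensional fibres. A *chart* is a PL map $f$ from an open subset of $L$ to $\mathbb R^n_*$ such that $(\pi,f)$ is an embedding onto a transverse hypersurface. A *radial structure* is a maximal atlas of charts that differ locally by composition with elements of $\Lambda$. By (T1), these elements are unique.

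Let $\Phi$ be the PL-invariant sheaf of radial structures on $P\times U$.

When $P$ is a point there is exactly one radial structure. Charts exist, since we may map into an affine hyperplane missing $0$. Given two charts $f,f'$, the formula $\gamma(af(u))=af'(u)$ defines a local homeomorphism. It is linear on the cone over $f(\sigma)$ for each $m$-simplex $\sigma$ on which $f$ and $f'$ are affine. So its germs lie in $\Lambda$.

The *cone* of a radial structure is $\widehat L=L\times(0,\infty)$, with the PL structure defined by the local homeomorphisms
$$\widehat f(w,a)=(\pi(w),af(w)).$$
It contains $L=L\times1$. A continuous function $a\colon L\to(0,\infty)$ is *admissible* if its graph in $\widehat L$ is transverse in these charts. The graph is then a PL submersion over $P$ with a radial structure.

For the constant structure on $P\times S^m$, the cone is $P\times\mathbb R^n_*$. Let $\mathcal N$ be the simplicial set of its admissible functions.

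**Lemma 4.1.** *$\mathcal N$ is weakly contractible. So is the subspace of functions equal to $1$ near a given closed subset of $S^m$.*

*Proof.* Given finitely many simplices $a$, choose positive affine functions $c^\pm$ on $[0,1]$ with $c^-(0)\le a\le c^+(0)$, $c^-\le1\le c^+$ and $c^\pm(1)=1$. By (T3), $\max(c^-(t),\min(a,c^+(t)))$ is a contraction. ∎

**Lemma 4.2.** *Let $\rho$ be a radial structure on $P\times U$. Let $r\colon P\to P_0$ be a PL retraction onto a compact subpolyhedron, and let $Q\subset U$ be compact. Near $P_0\times Q$, the structure $\rho$ is induced by a fibrewise PL embedding $e$ into the cone of $r^*(\rho|_{P_0})$. Over $P_0$ the map $e$ is the inclusion, and its image is the graph of an admissible function on a neighbourhood of $P_0\times Q$.*

*Proof.* If $f$ is a chart near a point of $P_0\times Q$, then $f_0(p,u)=f(rp,u)$ is a chart for $r^*(\rho|_{P_0})$. Define $e$ near that point by $\widehat f_0\circ e=(\pi,f)$. Changing $f$ by an element of $\Lambda$ does not change the germ of $e$. So these germs define a map near $P_0\times Q$.

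The composite of $e$ with the projection of the cone to $P\times U$ is a local homeomorphism by (T1). It is the identity on the compact set $P_0\times Q$, so it is an open embedding on a neighbourhood. ∎

Take $P_0$ to be a point and $Q=U=S^m$. It follows that a radial structure on an $S^m$-bundle is given, locally on the base, by a single chart whose image in each fibre meets every ray once. Two such charts differ by a locally constant map to $G$, by compactness of the fibre. This proves:

**Corollary 4.3.** *A radial structure on an $S^m$-bundle $L$ is the same as a flat $G$-bundle $\overline L$ with fibre $\mathbb R^n$, together with a fibrewise PL embedding of $L$ as a transverse hypersurface meeting every ray once.*

**Proposition 4.4.** *$\Phi$ is microflexible.*

*Proof.* Let $\rho_0$ be a structure on $\Delta\times U$, where $U$ is a neighbourhood of $R$. Let $\rho$ be a deformation of it near $Q\subset R$, with time parameter $t$.

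By Lemma 4.2, for small $t$ the structure $\rho$ is induced by an embedding $e$ into the cone of the constant deformation of $\rho_0$. Its image is the graph of an admissible function $a$. After shrinking, $a$ is defined on $\Delta\times[0,\epsilon]\times N$ for an open neighbourhood $N$ of $Q$, and $a=1$ at $t=0$.

By (T3) and (T4), there are admissible functions $a^-\le1\le a^+$ on $\Delta\times U$ which equal $1$ outside a compact subset of $\Delta\times N$, with both inequalities strict on $\Delta\times Q$. Put
$$b=\max(a^-,\min(a,a^+))$$
over $N$, and $b=1$ elsewhere. Then $b$ is admissible and equals $1$ at $t=0$. After decreasing $\epsilon$, it equals $a$ near $Q$.

The graph $H$ of $b$ is a PL submersion over $\Delta\times[0,\epsilon]$ with a radial structure. At $t=0$ it is $(\Delta\times U,\rho_0)$. Near $Q$, the map $e$ is a fibrewise open embedding into $H$.

By the union lemma, we can subdivide $\Delta$ and decrease $\epsilon$ so that, for each simplex $\tau$, the submersion $H$ has a product chart over $\tau\times[0,\epsilon]$ containing $\tau\times0\times R$. Apply isotopy extension in these charts, by induction over the simplices. At each step decrease $\epsilon$ so that the embeddings already constructed land in the chart. This extends $e$ to a fibrewise open embedding near $R$ which is the identity at $t=0$. Pulling back the radial structure of $H$ gives the required deformation. ∎

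Thus Theorem 2.1 applies to $\Phi$. Put $F=\Phi(S^m)$, $E=E_{S^m}$ and $Y=\Phi(\mathbb R^m)$. Then
$$F\to\mathrm{Sect}(E)\text{ is a homology equivalence, and $Y$ is $m$-connected.}\tag{4}$$

**Proposition 4.5.** *If $\mathrm{PL}_c(\mathbb R^m)$ is perfect, then $Y$ is $(m+1)$-connected.*

*Proof.* Let $D\subset S^m$ be a facet of the cube and put $D'=S^m\setminus\operatorname{int}D$. Let $K\subset G$ be the subgroup of elements equal to the identity near $D'$.

We first show that $\Phi(D\text{ rel }\partial)\simeq BK$. Extend a simplex of $\Phi(D\text{ rel }\partial)$ by the constant structure on $D'$. By Corollary 4.3 it has a global chart. We normalize this chart to be the inclusion at one parameter value; it is then the inclusion near $D'$ at all parameter values.

So $\Phi(D\text{ rel }\partial)$ is the quotient, by a free action of $K$, of the space of global charts that are standard near $D'$. Taking images makes this space fibre over the space of admissible functions equal to $1$ near $D'$. The base is contractible by Lemma 4.1, and the fibre is contractible by the Alexander trick. This proves the claim. By (1), it remains to show that $H_1(K)=0$.

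Coning embeds $\mathrm{PL}_c(\operatorname{int}D)$ in $K$. Let $T$ be a linear triangulation of $S^m$, and let $v$ be a vertex whose star lies in $\operatorname{int}D$. For $\lambda>0$, let $t_{T,v}(\lambda)\in K$ be the map that is linear on the cones of $T$, multiplies $v$ by $\lambda$, and fixes the other vertices.

These elements and $\mathrm{PL}_c(\operatorname{int}D)$ generate $K$. Indeed, given $g\in K$, choose $T$ so that $g$ maps the cone on each simplex linearly into the cone on a facet. Take $T$ fine enough that every vertex moved by $g$ has its star in $\operatorname{int}D$. Let $t$ be the product of the $t_{T,v}(\|gv\|)$ over those vertices. Then $gt^{-1}$ preserves $S^m$, so it lies in $\mathrm{PL}_c(\operatorname{int}D)$.

For fixed $\lambda$, all the $t_{T,v}(\lambda)$ are conjugate. To see this, cone a PL homeomorphism between two vertex links to get an orientation-preserving homeomorphism of the stars. By the disc theorem it extends to an element of $\mathrm{PL}_c(\operatorname{int}D)$, which conjugates one scaling to the other. Write $c(\lambda)\in H_1(K)$ for their common class.

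Finally, choose an $m$-simplex $\sigma\in T$ whose vertices have stars in $\operatorname{int}D$. Let $T'$ be the stellar subdivision at an interior point $w$ of $\sigma$. Then
$$\prod_{v\in\sigma}t_{T,v}(\lambda)=t_{T',w}(\lambda)\prod_{v\in\sigma}t_{T',v}(\lambda),$$
since both sides are multiplication by $\lambda$ on the cone over $\sigma$, and they agree on the other cones. Thus $(m+1)c(\lambda)=(m+2)c(\lambda)$, so $c(\lambda)=0$. Hence $H_1(\mathrm{PL}_c(\mathbb R^m))\to H_1(K)$ is onto. ∎

## 5. The lift and its fibre

**Proposition 5.1.** *The composite $\mathcal Q\to B\Gamma_n\to B\mathrm{PL}_n$ lifts to a map $\mathcal Q\to B\mathrm{PL}(S^m)$ with homotopy fibre*
$$Z=\operatorname{hocolim}\big(F\leftarrow S^m\times F\to E\big).$$
*The left map is the projection, and the right map is adjoint to the germ map.*

*Proof.* Let $\mathcal T$ be the stack of triples $(V,B,s)$, where $B$ is a PL $D^n$-bundle, $V$ is $B$ enlarged by the germ of an outer collar, and $s$ is a section of $B$. By the Alexander trick and uniqueness of collars, taking $L=\partial B$ gives $|\mathcal T|\simeq B\mathrm{PL}(S^m)$. Taking the germ of $V$ along $s$ gives the usual map to $B\mathrm{PL}_n$.

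Define three stacks over $\mathcal T$.

* An object of $\mathcal S_0$ is a sphere bundle $L$ with a radial structure, and a section $s$ of the disc bundle $B\subset\overline L$ bounded by $L$. Here $V$ is the germ of $\overline L$ along $B$.
* $\mathcal S_1\subset\mathcal S_0$ is the substack where $s$ lies in $L$.
* An object of $\mathcal S_2$ is an object of $\mathcal T$ with $s$ in $L=\partial B$, together with two germs along $s$. One is a radial structure on $L$. The other is an isomorphism $V\cong\widehat L$ that fixes $L$ and preserves its sides.

Passing to germs and restricting charts to $s$ gives a commutative diagram
$$\begin{array}{ccccc}
\mathcal S_0&\leftarrow&\mathcal S_1&\to&\mathcal S_2\\
\downarrow&&\downarrow&&\downarrow\\
{}[G\ltimes\mathbb R^n]&\leftarrow&[G\ltimes\mathbb R^n_*]&\to&[\Lambda].
\end{array}$$
The top row lies over $\mathcal T$. In each column, the normal microbundle of the Haefliger structure is the germ of $V$ along $s$, compatibly with the horizontal maps. We show that the vertical maps realize to weak equivalences.

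For the first two, compare fibres over $BG$ using Corollary 4.3. The choice of hypersurface is contractible by Lemma 4.1. So the maps on fibres are equivalent to the inclusions $D^n\subset\mathbb R^n$ and $S^m\subset\mathbb R^n_*$.

For $\mathcal S_2$, the isomorphism $V\cong\widehat L$ and the filling $(V,B)$ of $L$ are contractible choices, so we may forget them. Since $\mathrm{PL}(S^m,*)\simeq\mathrm{PL}_m$, we may also replace $L$ by its germ along $s$. What remains is a $\Lambda$-structure, together with the germ of a transverse hypersurface through the section $s$ of its normal microbundle. It suffices to extend such a germ $H$ from $\partial\Delta$ to $\Delta$.

Extensions exist locally. In adapted coordinates write $s(p)=(x(p),y(p))$. Extend the defining function to a PL function $\tilde h$, and use
$$\tilde h(p,y)+x(p)-\tilde h(p,y(p)).$$
Choose finitely many local extensions $H_i$ over open sets $P_i\subset\Delta$. Choose compact polyhedra $A_i\subset\operatorname{int}A_i'$ and $A_i'\subset P_i$ such that the $A_i$ cover $\Delta$. Using (T3) and (T4), push $H_i$ inwards, with support away from $A_i$, so that it passes strictly below $s$ over the frontier of $A_i'$.

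Over $p$, take the maximum of those $H_i$ with $p\in A_i'$. Near $s(p)$, only the $H_i$ passing through $s(p)$ contribute, and these have $p\in\operatorname{int}A_i'$. At least one of them is unchanged there. So the maximum is a transverse germ containing $s$, and it agrees with $H$ over $\partial\Delta$.

Thus $\mathcal Q$ is the homotopy pushout of the realized top row, and so maps to $|\mathcal T|$ over $B\mathrm{PL}_n$. The homotopy fibres of $|\mathcal S_0|$, $|\mathcal S_1|$ and $|\mathcal S_2|$ over $B\mathrm{PL}(S^m)$ are $F$, $S^m\times F$ and $E$. Taking homotopy fibres over a fixed base commutes with homotopy pushouts. ∎

**Lemma 5.2.** *If $Y$ is $(m+r)$-connected with $r\ge0$, then $Z$ is $(n+1+2r)$-connected.*

*Proof.* The space $F$ is connected and $\pi_1E\cong\pi_1S^m$, so van Kampen's theorem gives $\pi_1Z=1$. By (4), we may compute homology with $\Sigma=\mathrm{Sect}(E)$ in place of $F$.

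Excision gives $H_{k+m+1}(Z,E)\cong H_k(\Sigma)$. Up to sign, the boundary map is
$$\partial_k\colon H_k(\Sigma)\to H_{k+m}(E),\qquad\alpha\mapsto\mathrm{ev}_*([S^m]\times\alpha).$$
Also $\widetilde H_j(E)=0$ for $j<m$. It therefore suffices to show that $\partial_k$ is bijective for $k\le2r+1$ and surjective for $k=2r+2$.

Write $S^m=D_+\cup D_-$ and fix a section $s_0$. Let $\Omega\simeq\Omega^mY$ be the space of sections equal to $s_0$ over $D_-$. Put $E'=E|_{D_+}\cup s_0(S^m)\simeq Y\vee S^m$. The formula for $\partial_k$ maps the long exact sequence of $(\Sigma,\Omega)$ to that of $(E,E')$.

The map $H_k(\Omega)\to H_{k+m}(E')$ is bijective for $k=0$. For $k>0$ it is the iterated homology suspension $H_k(\Omega^mY)\to H_{k+m}(Y)$. For an $a$-connected space $A$, the counit $S^1\wedge\Omega A\to A$ is $(2a+1)$-connected. Each of $Y,\dots,\Omega^{m-1}Y$ is at least $(r+1)$-connected. So this map is bijective for $k\le2r+1$ and surjective for $k=2r+2$.

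Trivializing $E$ over $D_-$ gives $H_{k+m}(E,E')\cong H_k(Y,*)$. The map $H_k(\Sigma,\Omega)\to H_k(Y,*)$ is then induced by restriction to $D_-$. This is a fibration with $r$-connected fibre $\Omega$ and $(m+r)$-connected base. By the relative Serre spectral sequence, the map is bijective for $k\le m+2r+1$, hence for $k\le2r+2$.

The five lemma completes the proof. ∎

**Corollary 5.3.** *The map $\nu$ lifts to $B\mathrm{PL}(S^{n-1})$ with $(n+1)$-connected homotopy fibre $Z$. If $\mathrm{PL}_c(\mathbb R^{n-1})$ is perfect, then $Z$ is $(n+3)$-connected.*

*Proof.* The connectivity of $Z$ follows from (4), Proposition 4.5 and Lemma 5.2. In particular, $\pi_1\mathcal Q=\mathbb Z/2$, detected by orientation. The same holds for $B\Gamma_n$, since $X_n$ is $n$-connected. Proposition 3.1 now says that $\mathcal Q\to B\Gamma_n$ is a homology equivalence on universal covers. So it is a weak equivalence, and Proposition 5.1 gives the lift. ∎

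## 6. Pseudoisotopies and the main theorems

Let $W_n$ be the homotopy fibre of $B\mathrm{PL}(S^{n-1})\to B\mathrm{PL}_n$. Corollary 5.3 gives a fibre sequence
$$Z\to X_n\to W_n.\tag{5}$$
Comparing the actions on $S^{n-1}$ gives $\mathrm{PL}(S^{n-1})/O_n\simeq\mathrm{PL}_{n-1}/O_{n-1}$. Hence
$$\pi_{n+1+k}W_n\cong\pi_{n+1+k}(\mathrm{PL}_n/O_n,\mathrm{PL}_{n-1}/O_{n-1})\cong\pi_k\mathcal P(D^{n-1}).\tag{6}$$
The second isomorphism is the pseudoisotopy form of the Morlet–Burghelea–Lashof theorem [BL]. It compares smooth with PL structures, so it holds in all dimensions.

We use the following known results.

1. $\mathcal P(D^1)$ and $\mathcal P(D^2)$ are contractible, and $\mathcal P(D^3)\simeq\mathrm{Diff}_\partial(D^4)$ (Smale; Hatcher [H]).
2. $\pi_0\mathcal P(D^d)=0$ for $d\ge5$ (Cerf [C]).
3. $\pi_0\mathcal P(D^4)\to\pi_0\mathrm{Diff}_\partial(D^4)$ is onto, because every twisted 5-sphere is standard (Kervaire–Milnor; Smale).
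4. $\pi_1\mathcal P(D^d)\otimes\mathbb Q\ne0$ for $d=3,4$ (Watanabe [W]; Botvinnik–Watanabe [BoW, §1.1]).
5. $\pi_1\mathcal P(D^d)\cong\pi_3\mathrm{Wh}^{\rm Diff}(*)\cong\mathbb Z/2$ for $d\ge11$ ([I]; [WJR]; [BW]).

We also need nonvanishing below the stable range. The following application of Hatcher's disc-bundle construction may be known to experts.

**Lemma 6.1.** *$\pi_1\mathcal P(D^d)\ne0$ for all $d\ge5$.*

*Proof.* We use two theorems about Waldhausen's space $A(*)$.

* The $A$-theory Euler characteristic $B\to A(*)$ of a smooth bundle of compact manifolds over $B$ factors up to homotopy through the unit $QS^0\to A(*)$ [DWW].
* The image of $\eta^2\in\pi_3BSG=\pi_2^s$ in $\pi_3A(*)$ does not come from $\pi_3QS^0$ [BW].

Consider a fibration over $S^3$ with fibre $S^3$, with a section and with stable class $\eta^2$. Its Euler characteristic in $\pi_3A(*)$ is, up to sign, the image of $\eta^2$. So it is not fibre homotopy equivalent to a smooth bundle of compact manifolds. Assuming $\pi_1\mathcal P(D^d)=0$, we construct such a bundle.

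Let $f_t\colon S^2\to S^2$, $t\in S^2$, be a smooth family representing the generator of $\pi_2(\Omega^2S^2,\mathrm{id})\cong\pi_4S^2$. Its stable class is $\eta^2$. Put $N=S^2\times D^{d-1}$, and consider the embeddings
$$S^2\to\partial N=S^2\times S^{d-2},\qquad x\mapsto(f_t(x),x),$$
using the standard inclusion $S^2\subset S^{d-2}$. Their normal bundle $f_t^*TS^2\oplus\mathbb R^{d-4}$ is trivial as a family, since $d\ge5$. Attaching a 3-handle $h$ gives a smooth bundle $W\to S^2$. Its fibre is $D^{d+1}$, since the handles cancel when $f_t=\mathrm{id}$.

We have $\mathrm{Diff}(D^{d+1})\simeq O_{d+1}\times\mathcal P(D^d)$, so our assumption makes $W$ linear. Its vertical tangent bundle at a point of $N$ is trivial. Hence $W$ is trivial.

Multiply by $D^r$ with $r$ large. Attach a second 3-handle $h'$ along $S^2\times0\times\{z\}$, where $z\in\partial D^r$, with the standard framing. Call the resulting bundle $V\to S^2$. It arises in two ways by attaching one 3-handle to a trivial disc bundle:

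* by attaching $h'$ to $W\times D^r$;
* by attaching $h\times D^r$ to $(N\times D^r)\cup h'$.

An $S^2$-family of framed 2-spheres in a sphere of large dimension can be deformed to a constant family, by general position and because $\pi_2O=\pi_4O=0$. So each description gives a trivialization of $V$, compatible with collapsing the disc to obtain $S^3$.

There is a fibre homotopy equivalence $V_t\simeq D^3\cup_{f_t}D^3$. Under it, the two collapse maps differ by the suspension of $f_t$, up to a fixed reflection. Clutching the two trivializations therefore gives a smooth bundle over $S^3$ of the excluded fibre homotopy type. ∎

**Proof of Theorems A and B.** Since $Z$ is $(n+1)$-connected, (5) and (6) give the homomorphisms of Theorem A. They are bijective for $k=0$ and surjective for $k=1$. By (2),
$$H_1(\mathrm{PL}_c(\mathbb R^n))\cong H_1(\Omega^nX_n)\cong\pi_{n+1}X_n\cong\pi_0\mathcal P(D^{n-1}).$$
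By facts 1 and 2, and by [E] for $n=1$, the group $\mathrm{PL}_c(\mathbb R^n)$ is perfect for $n\ne4,5$. Corollary 5.3 then shows that $Z$ is $(n+3)$-connected for $n\ne5,6$. This completes Theorem A.

For any connected $M$, the group $\mathrm{PL}_0(M)$ is generated by homeomorphisms compactly supported in open balls ([Hu]; [E]). So it is perfect when $n\ne4,5$. By Epstein's theorem on the commutator subgroup, it is then simple.

The assertions in dimensions 4 and 5 follow from facts 1 and 3 and from [KPT]. ∎

**Proof of Theorem C.** Part 1 follows from Theorem A, fact 1 and the $n$-connectivity of $X_n$.

For $n\ge4$, the group $\pi_{n+2}X_n$ surjects onto $\pi_1\mathcal P(D^{n-1})$. The latter is nonzero by fact 4 and Lemma 6.1. This proves part 2.

For $n\ge6$, Theorem A and fact 2 show that $X_n$ is $(n+1)$-connected. So $\Omega^nX_n$ is simply connected, and (2) and the Hurewicz theorem give $H_2(\mathrm{PL}_c(\mathbb R^n))\cong\pi_{n+2}X_n$. For $n\ge12$ this group is $\mathbb Z/2$, by Theorem A and fact 5. This proves part 3.

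Finally, the conjecture holds for $n=1$ by [G1] and for $n=2,3$ by part 1. It fails for $n\ge4$ by part 2, since $n+2\le2n$. ∎
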